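\documentclass[12pt]{amsart}
\usepackage{latexsym,amssymb}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{defi}[prop]{Definition}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\p{\partial}
\def\e{\epsilon}
\def\B{\mathcal B}
\def\Ric{\mathrm{Ric}}
\def\Rm{\mathrm{Rm}}
\def\tr{\operatorname{tr}}

\begin{document}

\title[Isoperimetry and nonnegative scalar curvature]{A reverse isoperimetric inequality for nonnegative scalar curvature in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a ball on which a metric of nonnegative scalar curvature is $C^0$-close to the Euclidean one contains sets of prescribed volume with at most Euclidean perimeter. The inequality is strict unless the metric is flat near the center. This holds in every dimension $n\geq3$ and for continuous metrics. We deduce Shi's isoperimetric rigidity theorem in all dimensions with no decay rate, the existence of isoperimetric regions of every volume, and an improvement of the inequality by the ADM mass.
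\end{abstract}

\maketitle

\section{Introduction}

Scalar curvature and mass can be read from the isoperimetric behavior of a manifold, see \cite{Br}, \cite{Hu}. Shi \cite{Sh} considered three-manifolds with nonnegative scalar curvature whose metric tends to the Euclidean one at the rate $|x|^{-1}$, with two derivatives. He bounded the isoperimetric profile by the Euclidean one, with a correction given by the Hawking mass, and proved that only $\R^3$ has the Euclidean value at some volume. His proof follows an idea of \cite{BC} and uses the inverse mean curvature flow \cite{HI} and the Gauss--Bonnet theorem, so it is confined to dimension three. In this paper we remove the restriction on the dimension, the decay rate, and all assumptions on derivatives at infinity. We use the following notions, in which $\delta$ is the Euclidean metric and $B_r=\{|x|<r\}\subset\R^n$.

\begin{defi}
Let $g$ be a continuous metric on a connected manifold $M^n$, $n\geq3$.
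\begin{enumerate}
\item We say that $R\geq\Lambda$ on an open set if $g$ is there a locally uniform limit of smooth metrics with scalar curvature at least $\Lambda-o(1)$. We call $g$ {\rm flat} on an open set if that set is locally isometric to $\R^n$ as a metric space.
\item A complete $(M,g)$ is {\rm $C^0$-asymptotically flat} if the complement of a compact set is diffeomorphic to the exterior of a ball in $\R^n$, and in these coordinates $g\to\delta$ as $|x|\to\infty$.
\item A complete noncompact $(M,g)$ is {\rm locally Euclidean at infinity} if for all $L,\e>0$, every point outside some compact set is the center of a chart onto $B_L$ in which $|g-\delta|\leq\e$.
\end{enumerate}
\end{defi}

Clearly (2) implies (3). Write $|\Omega|$ and $P(\Omega)$ for volume and perimeter, let $\omega$ be the volume of the Euclidean unit ball, and put
$$
A(v)=\inf\{P(\Omega):|\Omega|=v\},\qquad I(v)=n\omega^{\frac1n}v^{\frac{n-1}n}.
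$$
Our main result is local.

\begin{theo}\label{local}
For each $n\geq3$ there are $\e_0,c>0$ with the following property. Let $v=\omega r^n$ and $0\leq\Lambda\leq r^{-2}$. Let $g$ be a continuous metric on $B_{5r}$ with $|g-\delta|\leq\e_0$ and $R\geq\Lambda$. Then there is a set $\Omega\Subset B_{5r}$ with
$$
|\Omega|=v,\qquad P(\Omega)\leq(1-c\Lambda r^2)I(v).
$$
If $g$ is not flat on $B_r$, then $\Omega$ can be chosen smooth, with $P(\Omega)<I(v)$.
\end{theo}

It has the following global consequences.

\begin{theo}\label{global}
Let $(M^n,g)$ be locally Euclidean at infinity, with $g$ continuous and $R\geq0$ outside a compact set.
\begin{enumerate}
\item For every $v>0$, the complement of any compact set contains a bounded set $\Omega$ with $|\Omega|=v$ and $P(\Omega)\leq I(v)$.
\item If $A(v_0)=I(v_0)$ for some $v_0>0$, then $g$ is flat outside a compact set.
\item For every $v>0$, the infimum $A(v)$ is attained.
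\end{enumerate}
\end{theo}

\begin{theo}\label{rigidity}
Let $(M^n,g)$ be smooth and $C^0$-asymptotically flat, with $R\geq0$. Unless $(M,g)$ is isometric to $\R^n$, we have $A(v)<I(v)$ for every $v>0$.
\end{theo}

Under the usual decay assumptions, the gain is bounded below by the mass.

\begin{theo}\label{mass}
Let $(M^n,g)$ be smooth and $C^0$-asymptotically flat, with $R$ nonnegative and integrable. Suppose that
$$
|g-\delta|+|x||\p g|+|x|^2|\p^2g|=O(|x|^{-\tau}),\qquad \tau>\tfrac{n-2}2,
$$
and let $\mathfrak m$ be the ADM mass. For every $v=\omega r^n$ and all sufficiently large $\rho$, there is a set $\Omega\subset\{\rho<|x|<2\rho\}$ with $|\Omega|=v$ and
$$
P(\Omega)\leq\big(1-c(n)\,\mathfrak m^2r^4\rho^{-2n}\big)I(v),\qquad c(n)>0 .
$$
\end{theo}

In dimension three, Shi's theorem gives isoperimetric regions of every volume \cite[Proposition K.1]{CCE}, and it has been extended to smooth $C^0$-asymptotically flat metrics, see \cite{BF}, \cite{BFM}. The closest earlier work is that of Antonelli, Fogagnolo, Nardulli and Pozzetta \cite{AFNP}. For continuous metrics in dimension three, they obtain sets with $P(\Omega)\leq I(|\Omega|)$, and isoperimetric regions, along sequences of small and of large volumes. They leave open the existence for every volume, which Theorem \ref{global} settles in all dimensions. They also ask whether $R\geq0$ and the Euclidean isoperimetric inequality on an open set force a continuous metric to be flat there. Theorem \ref{local}, applied to small balls, shows that it is locally isometric to $\R^n$.

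In higher dimensions, Cheng \cite{Ch} proved local rigidity for smooth metrics, assuming the Euclidean inequality for all volumes at once. Eichmair and Metzger \cite{EM} determined the large isoperimetric regions of asymptotically Schwarzschild manifolds. We know of no earlier result for an arbitrary single volume when $n\geq4$.

Some hypothesis of closeness to $\R^n$ is necessary. For $n\geq4$, the product of a small $2$-sphere with $\mathbb H^{n-2}$ has $R>0$, and $A(v)$ grows linearly. We do not recover the Hawking mass term of \cite{Sh}, for which Theorem \ref{mass} is our substitute. For metrics that are only continuous, our global rigidity statement is Theorem \ref{global}(2).

The proof has two parts. For a smooth, nearly flat metric we construct a domain whose perimeter has the right sign to second order. We then smooth $g$ by Ricci flow for a time $t$, and show that carrying this domain back to $g$ costs only $t^{1/2}|\log t|$ times an integral of scalar curvature. If no good domain exists, an iteration shows that the curvature tends to zero with $t$.

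Ricci flow was applied to scalar curvature of continuous metrics in \cite{Si}, \cite{Ba}, \cite{Bu}. Lemma \ref{pointwise} is close to the estimates of Ricci curvature by scalar curvature in \cite{Wa} and to the local maximum principle of \cite{LT}. The functional in Proposition \ref{smooth} is of the type studied in \cite{MT1}, \cite{CEM}, and expanding it in a divergence-free gauge is in the spirit of \cite{BM}. The deduction of existence from the inequality follows \cite{Na}, \cite{CCE}.

Section 2 collects known facts. Section 3 contains the proofs.

\section{Preliminary}

Throughout, $m=n-1$, $B=B_1$, $S=\p B$, and $G=\Ric-\frac12Rg$. The symbol $L_X$ denotes the Lie derivative. Positive constants $C,c$, and those implied by $O(\cdot)$, depend only on $n$ unless we say otherwise.

\begin{lemm}[\cite{KL}, \cite{Si}]\label{flow}
There is $\e_1(n)>0$ with the following property. Let $g$ be a continuous metric on $\R^n$, with $g-\delta$ compactly supported and $|g-\delta|\leq\e\leq\e_1$. Then the Ricci--DeTurck flow
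$$
\p_sg_s=-2\Ric(g_s)+L_Vg_s,\qquad V^k=g_s^{ij}\Gamma^k_{ij}(g_s),
$$
has a smooth solution for $s>0$, with $g_s\to g$ uniformly as $s\to0$ and
\begin{equation}\label{deriv}
|\p^j(g_s-\delta)|\leq C_j\e s^{-j/2},\qquad j\geq0.
\end{equation}
The solution map commutes with translations and satisfies $\sup|g_s-g'_s|\leq C\sup|g-g'|$. If $g$ is smooth, the solution is smooth up to $s=0$.
\end{lemm}

For a fixed $t>0$, let $\Phi_s$, $0<s\leq t$, be the flow of $-V$ with $\Phi_t=\mathrm{id}$. Then $\bar g_s=\Phi_s^*g_s$ is a Ricci flow. By \eqref{deriv}, for small $\e_1$,
\begin{equation}\label{distort}
|\Phi_s(x)-x|\leq\sqrt t,\qquad (s/t)^{C\e}g_t\leq\bar g_s\leq(t/s)^{C\e}g_t .
\end{equation}
Since $\Delta=g_s^{ij}\p_i\p_j-V^k\p_k$ on functions, the heat operator of $\bar g_s$ corresponds to $\Box=\p_s-g_s^{ij}\p_i\p_j$. In particular $\Box R=2|\Ric|^2$.

\begin{lemm}[John \cite{Jo}, see \cite{Ge}]\label{john}
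A $C^1$ map $F$ from a ball of $\R^n$ into $\R^n$ is injective if $1.05^{-1}|\xi|\leq|dF(\xi)|\leq1.05|\xi|$ everywhere.
\end{lemm}

The next lemma is York's decomposition \cite{Yo}, with its natural boundary condition.

\begin{lemm}\label{york}
A smooth symmetric tensor $h$ on $\bar B$ can be written as $h=L_Z\delta+\sigma+2f_1\delta$, with $Z$ smooth and $\|Z\|_{C^6}\leq C\|h\|_{C^6}$. Here $\tr\sigma=0$ and $\p_i\sigma_{ij}=0$ in $B$, $y^i\sigma_{ij}=0$ on $S$, and $f_1$ is orthogonal in $L^2(S)$ to the affine functions.
\end{lemm}

\begin{proof}
Minimize the $L^2$ norm of the trace-free part $\sigma$ of $h-L_Z\delta$. For $n\geq3$ this problem is coercive modulo conformal Killing fields, by the trace-free Korn inequality \cite{Da}. Its Euler--Lagrange equations, which are the stated conditions on $\sigma$, therefore form an elliptic boundary problem. The Schauder estimates bound a solution $Z$ in $C^{6,1/2}$. Adding dilation and special conformal fields to $Z$ changes $f_1$ by an arbitrary affine function.
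\end{proof}

We use the rigidity in the positive mass theorem only in the following form: \emph{a smooth complete connected manifold with $R\geq0$, which outside a compact set is isometric to the exterior of a Euclidean ball, is $\R^n$.} See \cite{SY}, \cite{Sc} for $n\leq7$, and \cite{BHHSZ}, \cite{BW} for the theorem in higher dimensions.

Finally, under the hypotheses of Theorem \ref{mass} one has \cite{MT2}
\begin{equation}\label{adm}
\lim_{\rho\to\infty}\int_{|x|=\rho}G_{ij}\frac{x^ix^j}{|x|}=-n(n-1)(n-2)\,\omega\,\mathfrak m .
\end{equation}

\section{Proof of the main theorems}

We begin with smooth metrics that are nearly flat. Put $W=\frac12(1-|y|^2)$ and $X=y^i\p_i$.

\begin{prop}\label{smooth}
Let $\gamma$ be a smooth metric on $\bar B_2$ with
$$
\|\gamma-\delta\|_{C^6(B_2)}\leq\eta,\qquad\|R_\gamma\|_{C^2(B)}\leq\eta^2,
$$
where $\eta\leq\eta_0(n)$. Then there are a number $D\geq0$, a smooth embedding $\Psi:B_{3/2}\to B_2$, a symmetric tensor $\beta$ on $B_{3/2}$ and a smooth function $\phi$ on $S$, with
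$$
\|\Psi-\mathrm{id}\|_{C^5}+\|\beta\|_{C^3}+\|\phi\|_{C^1}\leq C\eta,
$$
such that the following hold for the metric $\hat\gamma=\Psi^*\gamma$ and the domains $\Omega_a=\{|y|<1+\phi(y/|y|)+a\}$, $|a|\leq C_0(n)\eta^2$.
\begin{enumerate}
\item[(a)] $\hat\gamma=\delta+\beta+O(\eta^2)$ in $C^3$, and $\int_BW|\p\beta|^2dy\leq CD$.
\item[(b)] The volumes $|\Omega_a|$ cover the interval $[\omega-\eta^2,\omega+\eta^2]$.
\item[(c)] $P(\Omega_a)-m|\Omega_a|\leq\omega-\frac12\int_BWR\,dy-c_1D+C\eta^3$, where $c_1=c_1(n)>0$.
\item[(d)] The outer unit normal satisfies $\|\nu-X\|_{L^2(\p\Omega_a)}\leq C(D^{1/2}+\eta^2)$.
\item[(e)] $|\Rm|\leq C\eta(D/\eta^2)^{1/(n+5)}+C\eta^2$ on $B$.
\end{enumerate}
\end{prop}

\begin{proof}
Apply Lemma \ref{york} to $h=\gamma-\delta$. Extend $Z$ to $B_2$ by Stein's extension operator, and define $\sigma$ (trace-free) and $f_1$ there by $h-L_Z\delta=\sigma+2f_1\delta$. The linearized scalar curvature of $h$ in $B$ is $-2m\Delta f_1$, so $\|\Delta f_1\|_{C^2(B)}\leq C\eta^2$. Let $f$ be harmonic in $B$ and equal to $f_1$ on $S$. Extend it so that $\|f-f_1\|_{C^3}\leq C\eta^2$. With $\Psi(y)=y-Z(y)$ and $\beta=\sigma+2f\delta$, we have in $C^3$
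\begin{equation}\label{gauge}
\hat\gamma=\delta+\beta+O(\eta^2)=e^{2f}e^\sigma+O(\eta^2).
\end{equation}
In $B$ we have $f=\sum_{l\geq2}|y|^lf_l$, with $f_l$ a spherical harmonic of degree $l$. Define
$$
\phi(\theta)=-m\int_0^1s^{m-1}f(s\theta)\,ds=-\sum_{l\geq2}\frac{m}{l+m}f_l,\qquad
D=\int_BW|\p\sigma|^2+\int_Sf^2 .
$$
Green's formula reads $\int_BW\Delta F=\int_SF-n\int_BF$. Writing $\|f_l\|$ for the norm in $L^2(S)$, we get
\begin{equation}\label{modes}
\int_Bf^2=\sum\frac{\|f_l\|^2}{n+2l},\qquad\int_BW|\p f|^2=\sum\frac{l\,\|f_l\|^2}{n+2l}.
\end{equation}
This proves (a). Since $\int_Bf=\int_S\phi=0$, we have $|\Omega_a|=\omega+n\omega a+O(\eta^2)$, which proves (b).

For (c), consider the following function of a metric near $\delta$ and a radial graph $\p\Omega$ near $S$:
$$
\mathcal F=P(\Omega)-m|\Omega|+\frac12\int_BWR\,dy .
$$
It equals $\omega$ at $(\delta,B)$, and its first variation there vanishes. For variations of the domain, this is because $S$ has mean curvature $m$. For a variation $h$ of the metric, it follows from
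$$
\int_BW(\p_i\p_jh_{ij}-\Delta\tr h)=m\int_B\tr h-\int_S\big(\tr h-h(y,y)\big).
$$
By Taylor's formula, changing the metric by $O(\eta^2)$ in $C^3$ and the graph by $O(\eta^2)$ in $C^1$ therefore changes $\mathcal F$ by $O(\eta^3)$. So we may compute with the metric $e^{2f}e^\sigma$ and with $a=0$. We write $\simeq$ for equality up to $O(\eta^3)$.

A metric $k$ of determinant one has $R=-\p_i\p_jk^{ij}+k^{ij}\Gamma_{ip}^q\Gamma_{jq}^p$. As $\sigma$ is divergence-free, this gives in $B$
$$
R(e^\sigma)\simeq-\tfrac12\p_i\p_j(\sigma^2)_{ij}-\tfrac14|\p\sigma|^2+\tfrac12\p_p\sigma_{iq}\p_q\sigma_{ip}=-\tfrac14|\p\sigma|^2 .
$$
Hence
$$
R(e^{2f}e^\sigma)\simeq-\tfrac14|\p\sigma|^2+2m\sigma_{ij}\p_i\p_jf-m(n-2)|\p f|^2 .
$$
The vector field $Y=\sigma(y,\cdot)$ is divergence-free in $B$ and vanishes on $S$. Thus $\int_BW\sigma_{ij}\p_i\p_jf=\int_BY\cdot\p f=0$, and
\begin{equation}\label{intR}
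\frac12\int_BWR\simeq-\frac18\int_BW|\p\sigma|^2-\frac{m(n-2)}2\int_BW|\p f|^2 .
\end{equation}
The same two properties of $Y$ give $\p_r(\sigma(y,y))=0$ on $S$. So the Euclidean unit normal $\nu_0=\theta-\nabla\phi+O(\eta^2)$ of $\p\Omega_0$ satisfies $\sigma\nu_0=O(\eta^2)$ and $\sigma(\nu_0,\nu_0)\simeq0$. The area element of $\p\Omega_0$ is $e^{mf}(e^{-\sigma}(\nu_0,\nu_0))^{1/2}$ times the Euclidean one, and the volume element is $e^{nf}dy$. Therefore $\sigma$ does not contribute, and
\begin{align*}
P(\Omega_0)&\simeq n\omega+\int_S\Big(\frac{m^2}2f^2+m\phi\,\p_rf+m^2f\phi+\frac{m(m-1)}2\phi^2+\frac12|\nabla\phi|^2\Big),\\
|\Omega_0|&\simeq\omega+\frac{n^2}2\int_Bf^2+\int_S\Big(\frac m2\phi^2+nf\phi\Big).
\end{align*}
In $P(\Omega_0)-m|\Omega_0|$, the terms containing $\phi$ are
$$
\int_S\Big(m\phi(\p_rf-f)+\frac12\big(|\nabla\phi|^2-m\phi^2\big)\Big)=-\sum\frac{m^2(l-1)}{2(l+m)}\|f_l\|^2,
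$$
because $l(l+n-2)-m=(l-1)(l+m)$. By \eqref{modes}, the terms quadratic in $f$ alone, including the one in \eqref{intR}, add up to $\sum\frac{mn(l-1)}{2(n+2l)}\|f_l\|^2$. Altogether
$$
\mathcal F\simeq\omega-\frac18\int_BW|\p\sigma|^2-\sum_{l\geq2}\frac{m(n-2)\,l(l-1)}{2(n+2l)(l+m)}\|f_l\|^2\leq\omega-c_1D .
$$
This proves (c).

On $\p\Omega_a$ we have $\nu-X=-(f+\phi)\theta-\nabla\phi+O(\eta^2)$. Since $\|\phi\|_{H^1(S)}\leq C\|f\|_{L^2(S)}$, (d) follows.

Finally let $\max_{\bar B}|\p^2\beta|=b\eta$, so that $b\leq C$. As $|\p^3\beta|\leq C\eta$, there is a ball of radius $cb$ in $\{W\geq cb\}$ on which one fixed component of $\p^2\beta$ has absolute value at least $cb\eta$. Thus $\int_BW|\p\beta|^2\geq cb^{n+5}\eta^2$. Since $|\Rm|\leq C|\p^2\beta|+C\eta^2$, (e) follows from (a).
\end{proof}

Now let $g$ be as in Theorem \ref{local}, scaled so that $r=1$, with $|g-\delta|\leq\e\leq\e_0$. Cut off $g-\delta$ between $\p B_{9/2}$ and $\p B_5$, and let $g_s$ be the flow of Lemma \ref{flow}. Let $\kappa\geq0$ be the least nonnegative number such that
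\begin{equation}\label{kappa}
P(\Omega)\geq n\omega-\kappa\quad\text{for all smooth }\Omega\Subset B_4\text{ with }|\Omega|=\omega,
\end{equation}
both measured with $g$. Put
$$
N=4(n+5),\qquad u(x,s)=R(g_s)(x)+2s^{9N}.
$$
The constants are chosen in the following order, each depending only on $n$. We first reduce $\e_1$. All constants $C$ are then uniform for $\e\leq\e_1$. Next we choose a small time $t_0$, and last $\e_0\leq\e_1$.

\begin{lemm}\label{pointwise}
On $B_{7/2}\times(0,t_0]$ we have
$$
u\geq\Lambda+s^{9N}+s|\Ric|^2+\tfrac12s^2|\nabla\Ric|^2 .
$$
In particular $|R|\leq u$ and $0\leq\Box u\leq Cu/s$.
\end{lemm}

\begin{proof}
First let $g$ be smooth, with $R\geq\Lambda-\tau$ on $\bar B_4$ for some $\tau\geq0$. The evolution equations of Ricci flow and \eqref{deriv} give
\begin{align*}
\Box|\Ric|^2&\leq-2|\nabla\Ric|^2+C\e s^{-1}|\Ric|^2,\\
\Box|\nabla\Ric|^2&\leq C\e s^{-1}|\nabla\Ric|^2+C\e s^{-2}|\Ric|^2 .
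\end{align*}
So for small $\e_1$, the function $F=R-s|\Ric|^2-\frac12s^2|\nabla\Ric|^2$ satisfies $\Box F\geq0$ and $|F|\leq1/s$.

Let $q=16-|x|^2$ and $b=C_2s^{9N+1}q^{-18N-4}$. Then $\Box b\geq\big((9N+1)s^{-1}-Cq^{-2}\big)b$. This is nonnegative on the region $\{|x|<4,\ 0<s\leq1,\ q^2>C_1s\}$ if $C_1$ is large. Choose $C_2$ so that $b=2/s$ on the lateral boundary $q^2=C_1s$. There $F+b\geq1\geq\Lambda$. Also $F$ is continuous up to $s=0$, where it is at least $\Lambda-\tau$. The maximum principle gives $F\geq\Lambda-\tau-b$ in the region, and $b\leq s^{9N}$ on $B_{7/2}\times(0,t_0]$.

In general, apply this to the approximating metrics, cut off in the same way. By Lemma \ref{flow} their flows converge smoothly to $g_s$ for $s>0$.
\end{proof}

\begin{lemm}\label{backward}
Let $0<s\leq t\leq t_0$. Suppose that the Euclidean $3\sqrt t$-neighborhood $U'$ of an open set $U$ lies in $B_{7/2}$. Then
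$$
\int_U\big(u+\sqrt s\,|\p u|\big)(x,s)\,dx+s^{n/2}\sup_Uu(\cdot,s)\leq C\Big(\frac ts\Big)^{C\e}\int_{U'}u(x,t)\,dx .
$$
\end{lemm}

\begin{proof}
Let $\zeta=(1-|x-z|^2/t)_+$ be supported in $U'$, and let $\psi=s^\mu e^{C_3s/t}\zeta^2$. By \eqref{deriv} and Young's inequality,
$$
\p_s\psi+\p_i\p_j(g_s^{ij}\psi)\geq s^\mu e^{C_3s/t}\Big[\Big(\frac{\mu-C\e}s+\frac{C_3}t\Big)\zeta^2+|\p\zeta|^2-\frac{5n}t\zeta\Big].
$$
Where $\zeta>0$ we have $|\p\zeta|^2=4(1-\zeta)/t$. So the right side is nonnegative for $\mu=C\e$ and large $C_3$. As $u\geq0$ and $\Box u\geq0$, the integral $\int u\psi\,dx$ is nondecreasing in $s$. Integrating over $z$, we find that the integral of $u(\cdot,s)$ over the $\sqrt t$-neighborhood of $U$ is at most $C(t/s)^{C\e}\int_{U'}u(\cdot,t)$.

The coefficients of $\Box$ are uniformly smooth at scale $\sqrt s$, and $0\leq\Box u\leq Cu/s$. The interior parabolic estimates therefore give
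$$
\big(u+\sqrt s\,|\p u|\big)(x,s)\leq Cs^{-1-n/2}\int_{s/2}^s\int_{|x'-x|<\sqrt s}u .
$$
The lemma follows from these two bounds.
\end{proof}

We also need an interpolation estimate. Let $Q$ be one of $\Rm,\Ric,R$ at a time $s\leq t_0$, and let $0\leq K\leq9N$. Then
\begin{equation}\label{interp}
|Q|\leq s^K\text{ on a ball of radius }\sqrt s\ \Longrightarrow\ |\nabla^jQ|\leq Cs^{K-4}\text{ at its center},\ j\leq6 .
\end{equation}
Indeed, $|\p^JQ|\leq Cs^{-1-J/2}$ for $J=6(9N+1)$. The Landau--Kolmogorov inequality then gives $s^{j/2}|\p^jQ|\leq Cs^{K-(K+1)j/J}\leq Cs^{K-1}$.

Let $\B_t(p,\rho)$ denote the geodesic balls of $g_t$. For $t\leq t_0$ and $2\leq\rho\leq3$, we say that $H(t,\rho)$ holds if
$$
\int_{\B_t(0,\rho)}u(x,t)\,dx\leq t^{8N}\qquad\text{and}\qquad|\Rm(g_t)|\leq t^{3N}\text{ on }\B_t(0,\rho).
$$
We put
$$
d=t^{1/(4n+4)},\qquad\eta=t^{3N-5},\qquad E=t^{8N}.
$$
Note that $\sqrt t$ and $\eta$ are much smaller than $d$. The next lemma is the main step.

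\begin{lemm}\label{key}
Assume $H(t,\rho)$, and let $\operatorname{dist}_{g_t}(0,p)\leq\rho-1-2d$. Then Proposition \ref{smooth} applies to $g_t$ in normal coordinates at $p$. In the resulting coordinates $y$,
$$
\int_BWu(\cdot,t)\,dy+D\leq C\big(\kappa+t^{8N+1/3}\big).
$$
\end{lemm}

\begin{proof}
{\it Step 1: coordinates.} By Lemma \ref{backward}, $|R(g_t)|\leq t^{7N}$ on $\B_t(p,1+\frac32d)$. By \eqref{interp}, on $\B_t(p,1+d)$ we have $|\nabla^j\Rm|\leq Ct^{3N-4}$ and $|\nabla^jR|\leq Ct^{7N-4}$ for $j\leq6$. The Jacobi equation then shows that $\gamma=\exp_p^*g_t$ satisfies $\|\gamma-\delta\|_{C^6(B_{1+d})}\leq Ct^{3N-4}$. Since $g_t$ is $C^0$-close to $\delta$, Lemma \ref{john} shows that $\exp_p$ embeds $B_{1+d}$.

Extend $\gamma-\delta$ from $\bar B_{1+d/2}$ to $\bar B_2$, with comparable norm. The hypotheses of Proposition \ref{smooth} hold for small $t_0$. By means of $\exp_p\circ\Psi$ we regard $B$ and the $\Omega_a$ as subsets of $U=\B_t(p,1+d/2)$, and on them $\hat\gamma=g_t$.

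{\it Step 2: going back in time.} Fix $a$, and write $\Omega=\Omega_a$ and $\Sigma=\p\Omega$. For $0<s\leq t$, a subscript $s$ refers to the Ricci flow $\bar g_s=\Phi_s^*g_s$, and $u_s=u(\cdot,s)\circ\Phi_s$. Let $\lambda$ stand for any quantity of the form $C(t/s)^{C\e}(1+\log(t/s))^C$. By \eqref{distort}, norms and measures taken with $\bar g_s$ and with $g_t$ agree up to such factors. For small $\e_1$ we have $\int_0^t\lambda s^{-\alpha}ds\leq Ct^{1-\alpha}$ when $0\leq\alpha\leq\frac34$.

Lemma \ref{backward} gives $\int_U(u_s+\sqrt s|\nabla u_s|)\leq\lambda E$. Let $\Gamma$ be $\Sigma$, or a sphere $\{|y|=r\}$ with $\frac12\leq r\leq1$. The divergence theorem for $u_sX$ gives $\int_\Gamma u_s\leq\lambda s^{-1/2}E$. By Lemma \ref{pointwise},
\begin{equation}\label{ric}
\begin{gathered}
\|\Ric_s\|_{L^2(U)}+\sqrt s\,\|\nabla\Ric_s\|_{L^2(U)}\leq\lambda s^{-1/2}E^{1/2},\\
\|\Ric_s\|_{L^2(\Gamma)}\leq\lambda s^{-3/4}E^{1/2}.
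\end{gathered}
\end{equation}
Since $\frac d{ds}|\Omega|_s=-\int_\Omega R_s$, we have
\begin{equation}\label{vol}
\big||\Omega|_s-|\Omega|_t\big|\leq CtE .
\end{equation}
Put $T_s=\frac12L_X\bar g_s-\bar g_s$. The tensor $G_s$ is divergence-free, so
\begin{equation}\label{pohozaev}
\begin{split}
\frac d{ds}P_s(\Omega)&=\int_\Sigma\Big(G_s(\nu_s,\nu_s)-\frac12R_s\Big)\\
&=\int_\Sigma\Big(G_s(\nu_s-X,\nu_s)-\frac12R_s\Big)+\int_\Omega\Big(\frac{2-n}2R_s+\langle G_s,T_s\rangle\Big).
\end{split}
\end{equation}
The two terms containing only $R_s$ are bounded by $\lambda s^{-1/2}E$.

For the remaining boundary term, we use $|\p_s\nu_s|\leq\lambda|\Ric_s|$, \eqref{ric} and Proposition \ref{smooth}(d). They give
$$
\|\nu_s-X\|_{L^2(\Sigma)}\leq C\big(t^{1/4}E^{1/2}+D^{1/2}+\eta^2\big).
$$

For the remaining interior term, note that the connection of $\bar g_s$ changes at a rate at most $C|\nabla\Ric_s|\leq Cs^{-3/2}$. So the covariant derivative of $X$ with respect to $\bar g_s$ is bounded by $\lambda s^{-1/2}$. From $\p_sT_s=-L_X\Ric_s+2\Ric_s$ and \eqref{ric}, we get $\|\p_sT_s\|_{L^2(\Omega)}\leq\lambda s^{-1}E^{1/2}$. Hence $\|T_s-T_t\|_{L^2(\Omega)}\leq\lambda E^{1/2}$, and
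$$
\int_\Omega|G_s||T_s-T_t|\leq\lambda s^{-1/2}E .
$$
Next, $T_t=\frac12y^i\p_i\hat\gamma$, so $|T_t|\leq C|\p\beta|+C\eta^2\leq C\eta$. The part of $\Omega$ where $|y|>1-\eta$ has volume at most $C\eta$. On the rest we use Proposition \ref{smooth}(a), together with the bound
$$
\int_{|y|\leq1-\eta}\frac{|\Ric_s|^2}W\leq\lambda s^{-3/2}E\,|\log\eta|,
$$
which follows by integrating \eqref{ric} over the spheres. The Cauchy--Schwarz inequality yields
$$
\int_\Omega|G_s||T_t|\leq\lambda s^{-3/4}E^{1/2}\big(|\log\eta|^{1/2}D^{1/2}+\eta^{3/2}\big).
$$
Inserting these bounds in \eqref{pohozaev}, we obtain
$$
\Big|\frac d{ds}P_s(\Omega)\Big|\leq\lambda s^{-1/2}E+\lambda s^{-3/4}E^{1/2}\big(t^{1/4}E^{1/2}+|\log\eta|^{1/2}D^{1/2}+\eta^{3/2}\big).
$$
We integrate in $s$ and use Young's inequality. Since $\eta^3\leq t^{8N+1}$, we have for all $s$ and $a$
\begin{equation}\label{area}
\begin{split}
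|P_s(\Omega_a)-P_t(\Omega_a)|&\leq\frac{c_1}2D+Ct^{1/2}|\log t|E+C\eta^3\\
&\leq\frac{c_1}2D+t^{8N+1/3}.
\end{split}
\end{equation}

{\it Step 3: comparison with $g$.} As $s\to0$, the volume and perimeter of $\Phi_s(\Omega_a)$ with respect to $g$ differ from $|\Omega_a|_s$ and $P_s(\Omega_a)$ by $o(1)$, uniformly in $a$. We have $CtE\leq\eta^2/2$. So by \eqref{vol} and Proposition \ref{smooth}(b), for each small $s$ there is an $a$ such that $\Phi_s(\Omega_a)\Subset B_4$ has $g$-volume exactly $\omega$. For this $a$ we have $|\Omega_a|_t\leq\omega+CtE+o(1)$. Now \eqref{kappa}, \eqref{area} and Proposition \ref{smooth}(c) give
$$
n\omega-\kappa\leq n\omega-\frac12\int_BWR(g_t)\,dy-\frac{c_1}2D+Ct^{8N+1/3}+o(1).
$$
Let $s\to0$, and recall that $u(\cdot,t)=R(g_t)+2t^{9N}$.
\end{proof}

\begin{lemm}\label{iterate}
If $H(t,\rho)$ holds, $\rho-10d\geq2$ and $\kappa\leq t^{8N+1/3}$, then $H(t/2,\rho-10d)$ holds.
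\end{lemm}

\begin{proof}
Let $p$ be as in Lemma \ref{key}. On $\B_t(p,1-d)$ we have $W\geq d/4$, so the integral of $u(\cdot,t)$ over this ball is at most $Cd^{-1}t^{8N+1/3}$. Also $D\leq t^{8N}$. By Proposition \ref{smooth}(e) and the choice of $N$, we have $|\Rm(g_t)|\leq t^{3N+1}$ on this ball.

For $x\in\B_t(0,\rho-4d)$, we can choose $p$ on a minimizing geodesic from $0$ to $x$ so that $\B_t(x,d)\subset\B_t(p,1-d)$. At most $Cd^{-n}$ balls $\B_t(x,d)$ are needed to cover $\B_t(0,\rho-4d)$. Since $d^{-n-1}=t^{-1/4}$,
\begin{equation}\label{better}
\int_{\B_t(0,\rho-4d)}u(\cdot,t)\leq Ct^{8N+1/12},\qquad|\Rm(g_t)|\leq t^{3N+1}\text{ on }\B_t(0,\rho-4d).
\end{equation}

Let $t/2\leq s\leq t$. By Lemmas \ref{pointwise} and \ref{backward}, $|\Ric(g_s)|\leq s^{3N+5}$ on $\B_t(0,\rho-5d)$. By \eqref{interp}, $|\nabla^2\Ric(g_s)|\leq Ct^{3N+1}$ on $\B_t(0,\rho-6d)$. Along Ricci flow,
$$
\big|\p_s|\Rm|\big|\leq C\big(|\nabla^2\Ric|+|\Rm||\Ric|\big).
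$$
With \eqref{distort} and \eqref{better}, this gives $|\Rm(g_{t/2})|\leq Ct^{3N+1}$ on $\B_t(0,\rho-8d)$.

The bound on $\Ric$ also shows that a curve in $\B_t(0,\rho-8d)$ of $g_{t/2}$-length $L$ has a preimage under $\Phi_{t/2}$ of $g_t$-length at most $(1+t)L$. Hence a $g_{t/2}$-geodesic from $0$ of length less than $\rho-10d$ cannot leave $\B_t(0,\rho-9d)$. That is,
$$
\B_{t/2}(0,\rho-10d)\subset\B_t(0,\rho-9d).
$$
By Lemma \ref{backward} and \eqref{better}, the integral of $u(\cdot,t/2)$ over this set is at most $Ct^{8N+1/12}$. For small $t_0$ we have $Ct^{8N+1/12}\leq(t/2)^{8N}$ and $Ct^{3N+1}\leq(t/2)^{3N}$.
\end{proof}

We are ready to prove the theorems.

\begin{proof}[Proof of Theorem \ref{local}]
Let $t_k=2^{-k}t_0$, $\rho_0=3$ and $\rho_{k+1}=\rho_k-10\,t_k^{1/(4n+4)}$. For small $t_0$, all $\rho_k$ are at least $2$. By \eqref{deriv}, we can now choose $\e_0$ so that $H(t_0,3)$ holds.

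Suppose that $\kappa>0$. Let $k$ be the first index with $\kappa>t_k^{8N+1/3}$. By Lemma \ref{iterate}, $H(t_k,\rho_k)$ holds. Lemma \ref{key} with $p=0$ gives
\begin{equation}\label{stop}
\int_BWu(\cdot,t_k)\,dy+D\leq C\kappa .
\end{equation}
Since $u\geq\Lambda$, we get $\kappa\geq c\Lambda$. By the definition of $\kappa$, some smooth domain of volume $\omega$ has perimeter at most $n\omega-\kappa/2$. This proves both assertions in this case.

Suppose that $\kappa=0$. Then $H(t_k,\rho_k)$ holds for all $k$, and so $\Lambda=0$. Let $e_k$ be the exponential map of $g_{t_k}$ at $0$, restricted to $B_{3/2}$ in an orthonormal frame. As the curvature tends to zero and $g_{t_k}\to g$, we have $e_k^*g\to\delta$ uniformly. By Lemma \ref{john}, the $e_k$ are embeddings. A subsequence therefore converges to a local isometry from $B_{3/2}$ onto the $g$-ball of radius $3/2$ about $0$. This ball contains $B_1$, so $g$ is flat on $B_1$.

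With respect to $g$, the sets $e_k(B)$ have volumes tending to $\omega$ and perimeters tending to $n\omega$. By compactness in $BV$ and lower semicontinuity, a subsequence converges to a set $\Omega\Subset B_2$ with $|\Omega|=\omega$ and $P(\Omega)\leq n\omega$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{global}]
Parts (1) and (2) follow by applying Theorem \ref{local} in the charts centered at all distant points.

For (3), we first show that for each $\tau>0$ there is a compact set $K$ such that
\begin{equation}\label{infinity}
I(|F|)\leq(1+\tau)P(F)+\tau|F|\qquad\text{for all }F\subset M\setminus K\text{ of finite volume}.
\end{equation}
Choose $K$ so that the points outside it have charts onto $B_{10L}$ with $|g-\delta|\leq\e$. A maximal $L$-separated subset of $M\setminus K$ yields Lipschitz functions $\phi_\alpha\geq0$, each supported in one chart. They satisfy $\sum\phi_\alpha\leq1$, with equality outside $K$, and $\sum|\nabla\phi_\alpha|\leq C/L$. The sharp Euclidean Sobolev inequality in each chart gives
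$$
I(|F|)\leq n\omega^{\frac1n}\sum_\alpha\|\phi_\alpha\chi_F\|_{L^{n/(n-1)}}\leq(1+C\e)\Big(P(F)+\frac CL|F|\Big).
$$
This proves \eqref{infinity}.

Fix a smooth proper function $\varrho\geq0$ with $|\nabla\varrho|\leq2$. For a set $F$ of finite volume and perimeter, let $F_\rho=F\cap\{\varrho>\rho\}$ and $\mu(\rho)=|F_\rho|$. By the coarea formula, for almost every $\rho$,
\begin{equation}\label{slice}
P(F\setminus F_\rho)+P(F_\rho)\leq P(F)+4|\mu'(\rho)| .
\end{equation}
Take a minimizing sequence $F^j$ for $A(v)$, with corresponding functions $\mu_j$. Passing to a subsequence, we find a set $F$ such that $\chi_{F^j}-\chi_F$ has $L^1$ norm tending to zero on $\{\varrho<2j\}$. Put $w=v-|F|$. Cut $F^j$ at a level in $[j,2j]$ where \eqref{slice} holds and $|\mu_j'|\leq v/j$. Lower semicontinuity and \eqref{infinity} then give
$$
P(F)+I(w)\leq A(v).
$$
If $w=0$, then $F$ is a minimizer. Suppose that $w>0$. By (1), we can add to $F\setminus F_\rho$ a distant set of volume $w+\mu(\rho)$ and perimeter at most $I(w+\mu(\rho))$. So $A(v)\leq P(F\setminus F_\rho)+I(w+\mu)$. With \eqref{slice} and the concavity of $I$, this gives
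$$
P(F_\rho)\leq4|\mu'|+I'(w)\mu .
$$
As $\mu\to0$, \eqref{infinity} now implies $\mu^{(n-1)/n}\leq C|\mu'|$ for almost every large $\rho$. Hence $\mu$ vanishes for large $\rho$, and $F$ is bounded. By (1) we add to $F$ a distant set of volume $w$ and perimeter at most $I(w)$. The union is a minimizer.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rigidity}]
By Theorem \ref{global}, $A\leq I$. Suppose that $A(v_0)=I(v_0)$. Then $g$ is flat on some exterior region $\{|x|>\rho_0\}$. This region is simply connected, so it has a local isometry $F$ into $\R^n$. Fix a unit vector $e$ and let $F_j(x)=j^{-1}(F(jx)-F(je))$. Then $F_j^*\delta\to\delta$ locally uniformly on $\R^n\setminus\{0\}$.

By Lemma \ref{john}, $F_j$ is eventually injective on each fixed ball away from $0$. It therefore preserves distances up to a factor $1+o(1)$ on the concentric ball of a quarter of the radius. It follows that a subsequence converges to a rigid motion, and that for large $j$ in this subsequence $F_j$ embeds the annulus $\{1\leq|x|\leq3\}$. The image contains a round sphere of radius $2$, which separates the images of the two boundary spheres.

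So $M$ is exhausted by compact domains $M_j$ which near their boundaries are isometric to Euclidean balls. Attach to $M_j$ the exterior of the corresponding ball. By the positive mass theorem, $M_j$ is a Euclidean ball. Thus $M$ is complete, flat and simply connected.
\end{proof}

For Theorem \ref{mass} we need one more consequence of \eqref{stop}.

\begin{lemm}\label{einstein}
In the setting of \eqref{kappa}, suppose that $g$ is smooth and $\|g-\delta\|_{C^1(B_5)}\leq\e\leq\e_0$. Then every smooth symmetric tensor $\Theta$ supported in $B_{1/2}$ satisfies
$$
\Big|\int G(g)_{ij}\Theta^{ij}dx\Big|\leq C\|\Theta\|_{C^3}\big(\kappa^{1/2}+\e^2\big).
$$
\end{lemm}

\begin{proof}
If $\kappa=0$, then $g$ is flat on $B$. So assume that $\kappa>0$ and $\|\Theta\|_{C^3}=1$, and let $t=t_k$ be the time in \eqref{stop}. Comparing $g$ with its translates in Lemma \ref{flow} shows that $h_s=g_s-\delta$ satisfies $\|h_s\|_{C^1}\leq C\e$.

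Let $G_1$ be the linearization of $G$ at $\delta$, and put $J(s)=\int G_1(h_s)\cdot\Theta\,dx$. An integration by parts gives $\int G(g_s)\cdot\Theta\,dx=J(s)+O(\e^2)$. Since $G_1(L_V\delta)=0$,
$$
J'(s)=\int(-2\Ric+L_Vh_s)\cdot G_1^*\Theta\,dx=O\big(\|\Ric(g_s)\|_{L^2(B_{1/2})}+\e^2\big),
$$
where we moved the derivatives off $V$ and used $|V|\leq C\e$. By \eqref{stop} and Lemmas \ref{pointwise} and \ref{backward},
$$
\|\Ric(g_s)\|_{L^2(B_{1/2})}\leq C(t/s)^{C\e}s^{-1/2}\kappa^{1/2}.
$$
Hence $|J(0)-J(t)|\leq C(\kappa^{1/2}+\e^2)$.

It remains to bound $\int G(g_t)\cdot\Theta\,dx$. The Christoffel symbols of $g_t$ are bounded in both coordinate systems $x$ and $y$, so the change of coordinates has bounded second derivatives. The integral thus equals $\int G(\hat\gamma)\cdot\hat\Theta\,dy$, where $\|\hat\Theta\|_{C^1}\leq C$ and $\hat\Theta$ is supported in $\{|y|\leq\frac34\}$. We have $G(\hat\gamma)=G_1(\beta)+O(\eta^2)$. After one integration by parts, Proposition \ref{smooth}(a) bounds the integral by $C(D^{1/2}+\eta^2)$. Finally $D\leq C\kappa$ and $\eta^2\leq t^{4N+1/6}\leq\kappa^{1/2}$.
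\end{proof}

\begin{proof}[Proof of Theorem \ref{mass}]
By scaling we may take $r=1$. By Theorem \ref{local} we may assume that $\mathfrak m\neq0$. Fix a smooth function $\chi$ supported in $(\frac54,\frac74)$ with $\int\chi=1$, and put
$$
\Theta^{ij}=\chi\Big(\frac{|x|}\rho\Big)\frac{x^ix^j}{\rho|x|}.
$$
By \eqref{adm}, $|\int G\cdot\Theta\,dx|\geq c|\mathfrak m|$ for large $\rho$. A partition of unity splits $\Theta$ into at most $C\rho^n$ tensors, each bounded by $C$ in $C^3$ and supported in a ball of radius $\frac14$.

For each ball, make an affine change of coordinates so that its center is $0$ and $g(0)=\delta$. Then $\e=\|g-\delta\|_{C^1(B_5)}$ is at most $C'\rho^{-1-\tau}$, where $C'$ depends on $g$. Let $\kappa_*$ be the largest of the corresponding numbers $\kappa$. By Lemma \ref{einstein},
$$
|\mathfrak m|\leq C\rho^n\kappa_*^{1/2}+C(C')^2\rho^{n-2-2\tau}.
$$
The last term tends to zero, so $\kappa_*\geq c\,\mathfrak m^2\rho^{-2n}$ for large $\rho$. The corresponding chart lies in $\{\rho<|x|<2\rho\}$. It contains a domain of volume $\omega$ and perimeter at most $n\omega-\kappa_*/2$.
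\end{proof}

\end{document}
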